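\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\let\ge=\geqslant \let\le=\leqslant
\def\a{\alpha} \def\b{\beta} \def\d{\delta} \def\e{\varepsilon}
\def\g{\gamma} \def\s{\sigma} \def\t{\tau} \def\z{\zeta} \def\w{\omega}
\def\D{\Delta} \def\G{\Gamma} \def\S{\Sigma} \def\L{\Lambda}
\def\N{\mathcal{N}} \def\Re{\mathbb{R}} \def\Q{\mathbb{Q}} \def\Z{\mathbb{Z}}
\def\intr{\operatorname{int}} \def\proj{\operatorname{proj}} \def\dist{\operatorname{dist}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{axiom}{Axiom}
\numberwithin{equation}{section}

\begin{document}

\title[Equilibrium Selection in All Finite Games]{Axiomatic Equilibrium Selection \\ in All Finite Games}
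\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Govindan and Wilson proposed an axiom of backward induction and two axioms of invariance under which every solution of a generic extensive-form game contains a stable set in the sense of Mertens. We show that genericity is unnecessary and that more is true: in every finite game, their axioms force each solution to be a component of equilibria with nonzero index. In particular, stability itself violates one of the axioms as stated. We weaken that axiom and add three known properties of stable sets: perfection, composition of independent games, and acceptance of isolated uniformly hyperstable equilibria. Stability satisfies the resulting axioms, and any solution concept that satisfies them selects only stable sets, in every finite game. None of the three added axioms can be dropped, although in generic games perfection alone suffices.
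\end{abstract}

\maketitle

\section{Introduction}

Kohlberg and Mertens \cite{KM1986} proposed that the choice among Nash equilibria be settled by axioms, and Mertens \cite{M1989,M1991} found a solution concept, stability, with all the properties they asked for. The converse question is whether properties of this kind force a solution to be stable. Govindan and Wilson \cite{GW2012} showed that they do in two-player extensive-form games with generic payoffs. In \cite{GW}, henceforth GW, they treat any number of players. Their Axiom B asks that each solution contain a quasi-perfect equilibrium. Their Axioms D$^*$ and I$^*$ ask that solutions be unaffected by the addition of irrelevant dominated strategies and irrelevant players. They conclude that every solution of a generic extensive-form game contains a stable set. In their final section they point to two limitations: the result covers only generic games, and it does not say that a solution \emph{is} a stable set. This paper removes both.

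Our first result, Theorem \ref{thm ess}, uses exactly the axioms of GW. It shows that in every finite game each solution is a whole component of equilibria with nonzero index, and so contains a stable set. GW reach the conclusion about the index only for generic games and only from stronger axioms.

This result also shows that Axiom I$^*$ asks for more than was intended. Components with nonzero index can contain dominated strategies, so stability cannot satisfy all three axioms, contrary to the first assertion of Theorem 6.1 of GW. Example \ref{ex violation} confirms this directly. The reason is that Axiom I$^*$ lets an added player, by making a mistake, penalize one strategy of an original player and not another. We therefore restrict the axiom to embeddings in which such a mistake can only override an original player's choice. We call the restricted version Axiom I$^\circ$, and we prove that stability satisfies it.

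Our main result, Theorem \ref{thm stable}, characterizes stability on the domain of all finite games. Along with Axioms B, D$^*$, and I$^\circ$, it uses three known properties of stable sets. Solutions consist of perfect equilibria (Axiom P). The product of solutions of two unrelated games is a solution of the combined game (Axiom C). An isolated equilibrium that withstands all small payoff perturbations of all equivalent games is a solution (Axiom H). Stability is the largest solution concept with these six properties. No minimality requirement is imposed. For generic extensive-form games, Theorem \ref{thm generic} shows that Axioms C and H are not needed, which extends the exact conclusion of \cite{GW2012} to any number of players.

Mertens's definition has three ingredients, and the proof traces each to different axioms. The first is robustness: certain fixed-point problems on the graph of equilibria of perturbed games must have solutions. This comes from backward induction and invariance. The second is connectedness of that graph, which is much stronger than connectedness of the solution. It comes from Axiom P, because an added player can be made to announce which piece of the graph justifies a given perfect equilibrium, and his announcement cannot vary over a connected solution. The third is the use of rational cohomology. It comes from Axioms C and H. Playing a game alongside one whose equilibrium has index $m$ multiplies the relevant topological obstruction by $m$, so obstructions of finite order cannot sustain a solution.

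Several of our tools are borrowed. The auxiliary signaling game, and the device of letting a player revise a provisional choice to a dominated strategy, are from GW. Players who perform arithmetic are familiar from \cite{DGP2009,EY2010}, and games that encode polynomial equations from Datta \cite{D2003}. Pahl \cite{P2026} shows that isolated equilibria can have any index. Homotopy versions of stability are studied in \cite{M1991,GW2008}, and Mertens \cite{M1991} already used composition of games to restrict the coefficients of cohomology. What frees us from genericity is a construction that makes the players' regret smaller than any prescribed power of the size of the perturbation. We do not use the analysis of consistent beliefs in Sections 7 and 8 of GW.

Section 2 gives definitions and Section 3 the axioms. Section 4 states the results and shows that the added axioms are needed. Sections 5 and 6 prepare for the proofs, which are in Sections 7 and 8. Section 9 lists what remains open. The appendix verifies the invariance axioms for stability.

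\section{Finite Games}

A finite game $G$ has players $n\in\N$, pure strategy sets $S_n$, and mixed strategy sets $\S_n$, with $S=\prod_nS_n$ and $\S=\prod_n\S_n$. Let $K$ be the disjoint union of the sets $S_n$ and let $d=|K|$. We ignore the trivial game with $d=1$. A sequence of completely mixed profiles $\s^i$ \emph{supports} $\s$ if it converges to $\s$ and $\s$ is a best reply to every $\s^i$. A profile is \emph{perfect} if some sequence supports it. A behavioral profile $b$ of a game tree with perfect recall is \emph{quasi-perfect} \cite{vD1984} if it is the limit of completely mixed behavioral profiles $b^i$ such that every action used by $b$ at an information set begins a continuation strategy that is optimal there against every $b^i$. A component of Nash equilibria is \emph{essential} if its fixed-point index \cite{GPS1993,DG2000} is nonzero.

A \emph{solution concept} $\varphi$ assigns to every finite game $G$ a nonempty collection $\varphi(G)$ of nonempty, closed, connected sets of Nash equilibria, called \emph{solutions}. \emph{Essentiality} is the concept whose solutions are the essential components.

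We now define stability. For $\eta\in\Re^K_+$ let $|\eta_n|$ be the sum of player $n$'s coordinates and let $\|\eta\|=\max_n|\eta_n|$. Let $T=\{\eta\in\Re_+^K\mid \|\eta\|\le1\}$ and $T_\e=\e T$. In the perturbed game $G(\eta)$ each player $n$ must choose $\s_n\ge\eta_n$. Thus $\s$ is an equilibrium of $G(\eta)$ iff $\s\ge\eta$, with equality in every coordinate that is not a best reply to $\s$. Let $E$ be the set of $(\eta,\s)$ such that $\eta\in\intr T$ and $\s$ is an equilibrium of $G(\eta)$. For $X\subseteq E$, let $X_\e$ be the part of $X$ where $\|\eta\|<\e$.

A \emph{germ} is a semialgebraic set $X$ that, for some $\e_0>0$, is a closed subset of $E_{\e_0}$ with $X_\e$ nonempty and connected for all $\e\le\e_0$. Its \emph{limit set} $\L(X)$ consists of the limits of profiles $\s^i$ with $(\eta^i,\s^i)\in X$ and $\eta^i\to0$. Write $H_c^*$ for \v{C}ech cohomology with compact supports, with rational coefficients unless stated otherwise. The germ is \emph{essential} if for some $\e\le\e_0$ the proper map $\proj:X_\e\to\intr T_\e$ is nonzero on $H^d_c$. The same is then true over every nonempty open convex subset of $\intr T_\e$. In particular, small open cubes $(0,\e)^K$ can replace the sets $\intr T_\e$.

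\begin{definition}
A set is \emph{stable} if it is a Hausdorff limit of limit sets of essential germs. It is \emph{$2$-stable} if this holds with coefficients in $\Z/2$.
\end{definition}

This is the definition of Mertens \cite{M1989}. It agrees with the one in GW by \cite{M1991}, which eliminates the Hausdorff limits and compares the usual spaces of perturbations. We use the following results from \cite{M1989,M1991}, which hold for both choices of coefficients. Stable sets exist, are closed and connected, consist of perfect equilibria, and contain a proper equilibrium. A product of stable sets of unrelated games is stable. If a game is obtained from $G$ by duplicating pure strategies, then the stable sets of $G$ are the images of its stable sets.

We often use the Generic Local Triviality Theorem \cite[Theorem 9.3.2]{BCR1998}: a continuous semialgebraic map is locally a product, compatibly with finitely many given semialgebraic subsets, outside a closed lower-dimensional semialgebraic subset of its range. Applied to $\|\eta\|$, it shows that if $X$ is closed and semialgebraic in $E$, then for small $\e_0$ the set $X_{\e_0}$ has finitely many components, each a germ. When $X=\{(\eta,\s)\in E\mid \s\in U\}$ for a closed semialgebraic $U\subseteq\S$, we call these germs the \emph{branches over $U$}. In the next lemma, $U$ ranges over the closed semialgebraic neighborhoods of $\S^*$.

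\begin{lemma}\label{lem criterion}
Let $\S^*\subseteq\S$ be nonempty and closed.
\begin{enumerate}
\item $\S^*$ contains a stable set iff there is an essential branch over every $U$.
\item $\S^*$ is stable iff over every $U$ there is an essential branch $X$ with $\S^*\subseteq\L(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For sufficiency, let $U$ shrink to $\S^*$ and take a Hausdorff limit of the sets $\L(X)\subseteq U$. For necessity, suppose that $X^i$ are essential germs and that $\L(X^i)$ converges to a subset $\S'$ of $\S^*$. For large $i$, and then small $\e$, the connected set $X^i_\e$ lies in a branch over $U$. That branch is therefore essential. Some branch occurs for infinitely many $i$, and its limit set contains $\S'$.
\end{proof}

\section{The Axioms}

The first three axioms are those of GW.

\begin{axiom}[B]
If $G$ is the normal form of a game tree with perfect recall, then each solution of $G$ contains a profile that is equivalent, in Kuhn's sense, to a quasi-perfect equilibrium of the tree.
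\end{axiom}

Let $\bar G$ be obtained from $G$ by adding weakly dominated strategies, and regard $\S$ as a face of $\bar\S$. The added strategies are \emph{strongly irrelevant} if two conditions hold. First, the two games have the same Nash equilibria. Second, there is a multilinear map $f:\bar\S\to\S$, equal to the identity on $\S$, such that for all $\bar\s$ in a neighborhood of $\S$, each player $n$ ranks $\S_n$ against $\bar\s_{-n}$ in $\bar G$ as he does against $f_{-n}(\bar\s)$ in $G$.

\begin{axiom}[D$^*$]
Adding strongly irrelevant dominated strategies does not change the solutions.
\end{axiom}

\begin{definition}\label{def embedding}
Let $\tilde G$ have as players the \emph{insiders} $\N$ and a possibly empty set $O$ of \emph{outsiders}. Multilinear maps $f_n:\tilde\S_n\times\tilde\S_O\to\S_n$ \emph{strongly embed} $G$ in $\tilde G$ if $\tilde\S_O$ has a face $\bar\S_O$ such that:
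\begin{enumerate}
\item for each profile of the insiders, all Nash equilibria of the induced game among the outsiders lie in $\bar\S_O$;
\item $f_n(\cdot,\w)$ is surjective for each $n$ and each $\w\in\bar\S_O$;
\item for all $\tilde\s$ in a neighborhood of $\tilde\S_\N\times\bar\S_O$, all $n\in\N$, and all $\tilde\t_n$, we have $\tilde G_n(\tilde\s)\ge\tilde G_n(\tilde\t_n,\tilde\s_{-n})$ iff $G_n(f(\tilde\s))\ge G_n(f(\tilde\t_n,\tilde\s_{-n}))$.
\end{enumerate}
\end{definition}

\begin{axiom}[I$^*$]
If $f$ strongly embeds $G$ in $\tilde G$, then the solutions of $G$ are the $f$-images of the solutions of $\tilde G$.
\end{axiom}

\begin{example}\label{ex violation}
Stability violates Axiom I$^*$. Let $G$ be the following game, with rows $A,B,C$ and columns $L,R$:
\[
\left(\begin{array}{ll} 1,1 & 1,0\\ 1,1 & 0,0\\ 0,1 & 0,0\end{array}\right).
\]
Its only perfect equilibrium is $(A,L)$. Add an outsider who gets $1$ from $h$ and $0$ from $l$. When he plays $l$, a choice of $A$ is turned into $C$; all other choices are left as they are. Give the insiders the payoffs $G\circ f$. This is a strong embedding. In a slightly perturbed game, $A$ yields $1-\eta_l$ and $B$ yields $1-\eta_R$, so $B$ is the only best reply when $\eta_l>\eta_R$. An essential germ projects onto all small interior perturbations. Hence every stable set of $\tilde G$ contains $(B,L,h)$, and its image is not stable in $G$. $\Box$
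\end{example}

In Appendix B of GW, a mistake by an outsider is treated as a tremble imposed on the insiders. That is correct when the strategy imposed on an insider does not depend on what he chose, and we make this a requirement. Call a strong embedding \emph{overriding} if
\[
f_n(\tilde\s_n,\w)=(1-|\xi_n(\w)|)\,\pi_n(\tilde\s_n)+\xi_n(\w),
\]
where $\pi_n$ is induced by a surjection $\tilde S_n\to S_n$, and $\xi_n:\tilde\S_O\to\Re_+^{S_n}$ is a multilinear map with $|\xi_n|\le1$ that vanishes on $\bar\S_O$. The next axiom is weaker than Axiom I$^*$.

\begin{axiom}[I$^\circ$]
The conclusion of Axiom I$^*$ holds for overriding embeddings.
\end{axiom}

Our first additional axiom is equivalent, when there are two players, to the admissibility axiom of \cite{GW2012}. The second is one half of Mertens's decomposition property. In it, $G\times G'$ is the game in which two disjoint sets of players play $G$ and $G'$ separately.

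\begin{axiom}[P]
Every equilibrium in a solution is perfect.
\end{axiom}

\begin{axiom}[C]
If $\S^*\in\varphi(G)$ and $\S'\in\varphi(G')$, then $\S^*\times\S'\in\varphi(G\times G')$.
\end{axiom}

An equilibrium is \emph{uniformly hyperstable} if for each neighborhood $V$ of it there is $\d>0$ with the following property. Whenever duplicates of mixed strategies are added to the game and payoffs are then changed by at most $\d$, the resulting game has an equilibrium equivalent to a profile in $V$. By \cite{GW2005}, an isolated equilibrium is uniformly hyperstable iff its index is nonzero. The last axiom says that such an equilibrium is not to be rejected.

\begin{axiom}[H]
If $\s$ is an isolated and uniformly hyperstable equilibrium, then $\{\s\}$ is a solution.
\end{axiom}

\section{The Main Results}

We begin with the axioms of GW as they stand.

\begin{theorem}\label{thm ess}
If a solution concept satisfies Axioms B, D$^*$, and I$^*$, then in every finite game each of its solutions is an essential component. In particular, each solution contains a stable set.
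\end{theorem}

Essentiality satisfies these axioms, by the first assertion of Theorem 6.5 of GW, so it is the largest solution concept that does. In the game $G$ of Example \ref{ex violation}, the only component contains $(B,L)$. The three axioms are therefore incompatible with admissibility. With Axiom I$^\circ$ the conflict disappears, and we obtain our main result.

\begin{theorem}\label{thm stable}
Stability satisfies Axioms B, D$^*$, I$^\circ$, P, C, and H. If a solution concept satisfies these axioms, then in every finite game each of its solutions is a stable set. If it satisfies all of them except possibly P, then each of its solutions contains a stable set.
\end{theorem}

For a game tree $\G$ with perfect recall and terminal payoffs $u$, write $\G(u)$ for the resulting game. Payoffs are \emph{generic} if they lie outside a closed lower-dimensional semialgebraic set that depends only on $\G$. Two sets of profiles are \emph{equivalent} if each profile in either set is equivalent, in Kuhn's sense, to one in the other.

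\begin{theorem}\label{thm generic}
If a solution concept satisfies Axioms B, D$^*$, I$^\circ$, and P, then for generic $u$ each solution of $\G(u)$ is equivalent to a stable set. Without Axiom P, each solution has a subset that is equivalent to a stable set.
\end{theorem}

\subsection{Comparison with the Generic Case}
Theorem \ref{thm ess} strengthens the implication in Theorem 6.1 of GW with no change in the axioms. It also extends their Theorem 6.5, which uses stronger invariance axioms and the reduced normal form of a generic game. The second statement of Theorem \ref{thm generic} recovers their implication for generic games from axioms that stability does satisfy. The first statement shows that perfection can play the role for which they considered a minimality axiom.

\subsection{The Need for the Added Axioms}
The following games are used both here and in the proof of Theorem \ref{thm stable}.

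\begin{example}\label{ex equations}
Player $0$ has strategies $0,\ldots,4$. The first pays him $1$ and the others pay $0$. Define the complex number
\[
w(\s_0)=(\s_{0,1}-\s_{0,2})+\sqrt{-1}\,(\s_{0,3}-\s_{0,4}).
\]
Let $p_1,\ldots,p_r$ be real polynomials that are affine in $\s_0$ and in each of the variables $\z_1,\ldots,\z_r$ separately. Add $2r$ players with actions $\pm1$, and denote their mean actions by $\z_1,\ldots,\z_r,y_1,\ldots,y_r$. The player who chooses $\z_j$ gets $\z_jy_j$, and the one who chooses $y_j$ gets $y_jp_j(\z,\s_0)$. If $\eta$ is small and all the means lie in $[-3/4,3/4]$, then these players must be indifferent in any equilibrium of the perturbed game. So such a profile is an equilibrium iff $\s_{0,k}=\eta_{0,k}$ for $k\ge1$, $y=0$, and $p(\z,\s_0)=0$. $\Box$
\end{example}

\begin{proposition}
The second statement of Theorem \ref{thm stable} fails if any one of Axioms P, C, and H is omitted.
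\end{proposition}

\begin{proof}
Essentiality satisfies all the axioms other than P, and it selects an unstable set in Example \ref{ex violation}. By the results quoted in Section 2 and Proposition \ref{prop verify}, $2$-stability satisfies all the axioms other than H. The concept that selects both the stable and the $2$-stable sets satisfies all of them other than C. It therefore suffices to exhibit a $2$-stable set that contains no stable set.

In Example \ref{ex equations}, let $z=\z_1+\sqrt{-1}\,\z_2$ and take the real and imaginary parts of the equation $z\bar w=w/2$. Let $\S^*$ be the circle of equilibria with $y=0$ and $|z|=1/2$. The part $X$ of $E$ with $y=0$ and $|z|=1/2$ is the real blow-up of the space of small perturbations along $\{w=0\}$. Thus $X_\e$ is a connected nonorientable $d$-manifold, and its projection has degree one modulo $2$. Hence $\S^*=\L(X)$ is $2$-stable. Now let $U$ be given by $1/4\le|z|\le3/4$ and $|y_j|\le3/4$. The only branch over $U$ retracts onto $X$ by a proper deformation, and $H_c^d(X_\e;\Q)=0$. By Lemma \ref{lem criterion}, $\S^*$ contains no stable set.
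\end{proof}

The same example shows that genericity cannot be dropped from Theorem \ref{thm generic}.

\section{Removable Sets}

Let $Z$ be a compact semialgebraic subset of $T\times\S$ and let $\partial Z$ be its part over $\partial T$. Call $Z$ \emph{removable} if the projection $\partial Z\to\partial T$ extends to a continuous map $Z\to\partial T$. We use three standard facts. For the first two, see \cite[Chapters 8 and 6]{S1966}.

\begin{enumerate}
\item[(T1)] If $H^q(Z,\partial Z;\Z)=0$ for $q>d$, and the projection is zero on $H^d(T,\partial T;\Z)$, then $Z$ is removable. This is Hopf's extension theorem.
\item[(T2)] Let $Y$ be a closed subset of an oriented $k$-manifold. Then $H^q_c(Y;\Z)=0$ for $q>k$, and $H_c^k(Y;\Z)$ is free, with one generator for each component of the manifold that is contained in $Y$.
\item[(T3)] The projection $Z/\partial Z\to T/\partial T$ defines an element of the $d$-th stable cohomotopy group of $(Z,\partial Z)$. This group is finitely generated, and the element has finite order iff the projection is zero in rational cohomology \cite{S1953}. If $\dim Z\le 2d-4$ and the element is zero, then $Z$ is removable. The last statement follows from the suspension theorem and the exact cohomotopy sequence of the pair \cite{S1949}.
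\end{enumerate}

A \emph{max-polynomial} is a function built from constants and coordinates by finitely many sums, products, and maxima. Every open semialgebraic set is a finite union of sets defined by finitely many strict polynomial inequalities \cite[Theorem 2.7.2]{BCR1998}. It is therefore the set where some nonnegative max-polynomial is positive. Applying this to the sets where a function is positive and negative, we see that \emph{every continuous semialgebraic function on a semialgebraic set has the same sign, at every point, as some max-polynomial}.

\begin{lemma}\label{lem steering}
Let $Z[x]\subseteq T\times\S$ be a semialgebraic family of compact sets that are removable for all small $x>0$. There is a map $v(x,t,\s)\in\Re^K$, whose coordinates are max-polynomials, such that for all small $x>0$ and all $(t,\s)\in Z[x]$, the point $t$ does not maximize $\langle\,\cdot\,,v(x,t,\s)\rangle$ over $T$.
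\end{lemma}

\begin{proof}
Fix $c\in\intr T$. By generic local triviality, for small $x_0$ we can identify the pairs $(Z[x],\partial Z[x])$, $0<x\le x_0$, with $(Z,\partial Z)=(Z[x_0],\partial Z[x_0])$. The projection to $T$ becomes a continuous semialgebraic map $t(x,z)$ on $(0,x_0]\times Z$.

Take a continuous extension $Z\to\partial T$ of $t(x_0,\cdot)|_{\partial Z}$. Approximate it by a polynomial map, and splice the result with $t(x_0,\cdot)$ near $\partial Z$ by means of a semialgebraic cutoff function. This yields a continuous semialgebraic map $h_0:Z\to\Re^K\setminus\{c\}$ that equals $t(x_0,\cdot)$ on $\partial Z$. By triangulating the pair, choose a semialgebraic retraction of $Z\times[0,1]$ onto $(Z\times\{0\})\cup(\partial Z\times[0,1])$. If it sends $(z,1)$ to $(z',s)$, put
\[
h(x,z)=\begin{cases}h_0(z')&\text{if } s=0,\\ t((1-s)x_0+sx,\,z')&\text{if } z'\in\partial Z.\end{cases}
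\]
Then $h$ is continuous and semialgebraic, it never equals $c$, and it equals $t(x,z)$ when $z\in\partial Z$.

Regard $h$ as a function of $(x,t,\s)$, and let $v_k$ be a max-polynomial with the same sign as $c_k-h_k$. Then $\langle c-h,v\rangle>0$. If $t$ is interior, it is not a maximizer because $v\ne0$. If $t\in\partial T$, then $h=t$, so $c$ does better than $t$.
\end{proof}

\section{From Fixed-Point Problems to Games}

We first show that added players can evaluate max-polynomials. The evaluation must be exact along a supporting sequence, and not only in the limit.

\begin{lemma}\label{lem calculators}
Let $\psi$ be a max-polynomial in the mixed strategies of some given players. One can add finitely many players, called calculators, and choose an affine function $z$ of the mixed strategy of one of them, with the following property. If $\s^i\to\s$, and the calculators' strategies in $\s$ are best replies to every $\s^i$, then $z(\s^i)=\psi(\s^i)$ for all large $i$. This holds whatever the payoffs of the given players are.
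\end{lemma}

\begin{proof}
Suppose first that $\psi=\max_{1\le j\le r}q_j$, where each $q_j$ is affine in each given player's strategy. Let $M=1+\max_{j,\s}|q_j(\s)|$. Add a \emph{register} with actions $\pm M$ and mean action $z$, and a \emph{checker} with actions $0,1,\ldots,r$. The checker gets $0$ from action $0$ and $q_j-z$ from action $j\ge1$. The register gets $1$ if he plays $-M$ and the checker plays $0$, or if he plays $M$ and the checker does not play $0$. Otherwise he gets $0$.

Suppose $z(\s^i)<\psi(\s^i)$ for infinitely many $i$. Then the checker does not use action $0$ in $\s$. So for large $i$ the register's only best reply to $\s^i$ is $M$, and hence $z(\s^i)\to M$. This is impossible, since $\psi\le M-1$. The reverse inequality is excluded in the same way.

Such pairs of players can copy a value into a new register, and can form sums, constant multiples, maxima, and products of the values of distinct registers. The general case follows by induction on the construction of $\psi$.
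\end{proof}

The value $z$ can appear as a coefficient in the payoffs of any of the given players. This is so even when $\psi$ depends on that player's own strategy, since he takes $z$ as given.

A \emph{test} of $G$ consists of finite sets $A_n$, maps $\kappa_n:S_n\times A_n\to S_n$ extended bilinearly, and a vector $v(x,t,\rho)\in\prod_n\Re^{A_n}$ of max-polynomials in $x\in[0,1]$, $t\in\prod_n\D(A_n)$, and $\rho\in\S$. When player $n$ chooses $\rho_n$, the strategy carried out is
\[
f_n(x,t,\rho_n)=(1-x)\rho_n+x\,\kappa_n(\rho_n,t_n).
\]
Writing $\s=f(x,t,\rho)$, define the \emph{regret}
\[
R(x,t,\rho)=\sum_n\Big[\max_{s\in S_n}G_n(f_n(x,t,s),\s_{-n})-G_n(\s)\Big]+\max_{t'}\langle t'-t,v(x,t,\rho)\rangle .
\]
If $R(x,t,\rho)=0$, we call $\s$ an \emph{$x$-outcome} of the test.

The test is \emph{overriding} if $A_n=S_n\cup\{*\}$, with $\kappa_n(s,*)=s$ and $\kappa_n(s,a)=a$ for $a\in S_n$. Whenever $A_n=S_n\cup\{*\}$, we identify $\prod_n\D(A_n)$ with $T$ by omitting the coordinates $*$, and we take the corresponding coordinates of $v$ to be zero. For an overriding test, $f_n=(1-x|t_n|)\rho_n+xt_n$. Hence for $x<1$ an $x$-outcome is an equilibrium of $G(xt)$.

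\begin{proposition}\label{prop test}
Fix a test of $G$. Let $\varphi$ satisfy Axioms B, D$^*$, and I$^*$; if the test is overriding, Axiom I$^\circ$ can replace I$^*$. Let $\S^*\in\varphi(G)$. Let $F\subseteq\S$ be a compact semialgebraic set that contains no $x$-outcome for any small $x>0$.
\begin{enumerate}
\item Some point of $\S^*$ is the limit of a sequence outside $F$.
\item Suppose that the test is overriding and that $\varphi$ satisfies Axiom P. Let $W^1,\ldots,W^r$ be disjoint open semialgebraic subsets of $\S$ such that every sequence that supports a point of $\S^*$ lies eventually in their union. Then there is a single index $j$ such that every point of $\S^*$ is supported by a sequence in $W^j$, and some point of $\S^*$ is supported by a sequence in $W^j\setminus F$.
\end{enumerate}
\end{proposition}

\begin{proof}
We enlarge $G$ three times and then apply Axiom B.

\step{Step 1---The Exponent.} For small $x>0$, the minimum of $R(x,\cdot,\cdot)$ over the compact set $\{(t,\rho)\mid f(x,t,\rho)\in F\}$ is positive; take it to be $1$ if the set is empty. This minimum is a semialgebraic function of $x$. By \cite[Proposition 2.6.1]{BCR1998}, there is therefore an integer $L\ge2$ such that for all small $x>0$,
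\begin{equation}\label{eq loj}
f(x,t,\rho)\in F\quad\Longrightarrow\quad R(x,t,\rho)\ge x^{L-1}.
\end{equation}

\step{Step 2---Adding Players.} Let $J=\N\cup\{\a,\b\}$, where $\a$ and $\b$ are new labels. Define a game $G^1$ with the following players, together with the calculators needed to evaluate their payoffs.
\begin{itemize}
\item For each $j\in J$, a \emph{sender} plays $h$ or $l$; let $x_j$ be the probability of $l$. He gets $0$ from $h$ and $1-(|J|+1)r_j$ from $l$, where $r_j$ is defined next.
\item A \emph{receiver} chooses $j\in J$ with probability $r_j$. He gets $x_n^L$ from $n\in\N$, $x_\a$ from $\a$, and $x_\b$ from $\b$.
\item For each $n\in\N$, a \emph{controller} chooses $t_n\in\D(A_n)$. He gets $v_a(x_1,t,\rho)$ from action $a$.
\item Each \emph{insider} $n$ chooses $\rho_n\in\S_n$ and gets $G_n(\s)$, where $\s_m=f_m(x_m,t,\rho_m)$ for every $m\in\N$. This payoff is multilinear, because the strategies $\s_m$ depend on disjoint sets of players.
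\item For part (2) only, a \emph{reporter} chooses $j\in\{1,\ldots,r\}$ and gets $\psi_j(\s)$. Here $\psi_j$ is a nonnegative max-polynomial that is positive on $\S$ exactly on $W^j$.
\end{itemize}

Fix any $\rho$ and any equilibrium of the induced game among the outsiders. The calculators are exact, by Lemma \ref{lem calculators} applied to a constant sequence. Some $j$ has $r_j\ge1/|J|$, and then $x_j=0$. As $j$ is a best reply for the receiver, all his actions pay zero, so every sender plays $h$. That in turn requires $r_j\ge1/(|J|+1)$ for every $j$. We have shown that
\begin{equation}\label{eq pooling}
x_j=0\quad\text{and}\quad r_j>0\qquad\text{for all }j\in J.
\end{equation}
Thus $G^1$ strongly embeds $G$, with $\bar\S_O$ the face on which all senders play $h$. If the test is overriding, so is the embedding, with $\xi_n=x_nt_n$. Hence $G^1$ has a solution $\S^1$ whose projection on the coordinates $\rho$ is $\S^*$.

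\step{Step 3---Adding Dominated Strategies.} Call the insiders and the controllers the \emph{core} players. Obtain $G^2$ by giving each core player a \emph{marked} copy of each of his pure strategies. Marks are ignored in all payoffs, with two exceptions. A player who uses a marked strategy loses $1$ if sender $\b$ plays $l$. And the receiver's action $\a$ pays $1$ if sender $\a$ plays $l$ or some player uses a marked strategy. Let $m_c$ be the probability that core player $c$ uses a marked strategy. The receiver's payoff from $\a$ is now
\[
\hat x_\a=1-(1-x_\a)\textstyle\prod_c(1-m_c)\ \ge\ \max_c m_c.
\]
From here on, $\rho$ and $t$ denote the core players' strategies with the marks erased.

Each marked strategy is weakly dominated by its original, so the equilibria of $G^1$ are equilibria of $G^2$. Conversely, suppose $m_c>0$ in an equilibrium of $G^2$. Then $x_\b=0$, since otherwise marks are strictly inferior. So $\hat x_\a>x_\b$, whence $r_\b=0$ and $x_\b=1$, a contradiction. The two games therefore have the same equilibria.

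Map each pure profile of $G^2$ to one of $G^1$ by erasing the marks and, if there were any, changing sender $\a$'s action to $l$. The multilinear extension of this map erases marks and replaces $x_\a$ with $\hat x_\a$. Apart from sender $\a$ himself, only the receiver's payoff depends on that sender's action. Hence the map preserves every player's payoff from each of his original strategies. The marked strategies are thus strongly irrelevant, and $\S^1\in\varphi(G^2)$ by Axiom D$^*$.

\step{Step 4---A Game Tree.} Let the players of $G^2$ move in turn, none of them observing any other. Each core player moves twice. He first makes a provisional choice $s$ among his unmarked strategies. Then he either confirms $s$ or replaces it with any marked strategy. The normal form of this tree is obtained from $G^2$ by duplicating pure strategies, which is an overriding embedding. So it has a solution with image $\S^1$.

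By Axiom B, the tree has a quasi-perfect equilibrium $b$, with associated sequence $b^i$, that induces a profile $\bar\s\in\S^1$. Let $\bar\s^i$ be the profile of $G^2$ induced by $b^i$. At each of a player's moves, $b$ uses only actions that are optimal against $b^i$. Hence the sequence $\bar\s^i$ supports $\bar\s$ in $G^2$.

\step{Step 5---Bounding the Regret.} Evaluate all quantities at $\bar\s^i$, with $i$ large, so that the calculators are exact. By \eqref{eq pooling}, the receiver uses all his actions in $\bar\s$. He is therefore indifferent among them against $\bar\s^i$:
\[
x_n^L=\hat x_\a=x_\b\qquad\text{for all }n\in\N.
\]
Let $x$ be the common value of the $x_n$. It is positive and tends to zero with $i$.

Fix a core player $c$. For an unmarked strategy $s$, let $g(s)$ be the amount by which its payoff falls short of the best one. These amounts are bounded by a constant $M$ that does not depend on $i$. Consider the information set that follows the provisional choice $s$.
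\begin{itemize}
\item If $b$ confirms $s$ with positive probability, then confirming is as good as switching to the marked copy of a best reply. Hence $g(s)\le x_\b$.
\item Otherwise, under $b^i$ the probability that $s$ is chosen and confirmed is at most the probability that it is chosen and replaced.
\end{itemize}
The strategies of the second kind are thus played unmarked with total probability at most $m_c$. The expectation of $g$ under player $c$'s strategy, with marks erased, is therefore at most $x_\b+2Mm_c\le(1+2M)x^L$. Summing over the core players gives $R(x,t,\rho)=O(x^L)$. By \eqref{eq loj}, $\s^i=f(x,t,\rho)$ lies outside $F$ for large $i$. Since $\s^i$ converges to a point of $\S^*$, part (1) follows.

\step{Step 6---Connectedness.} Assume now the hypotheses of part (2). Take any sequence that supports a point of $\S^1$ in $G^2$. Let $\s^i\in\S$ be the profiles that are carried out along it. They are completely mixed and converge to the projection $\rho\in\S^*$ of that point. Because the test is overriding, an insider's best replies along the sequence are his best replies to $\s^i$ in $G$. So $\s^i$ supports $\rho$, and for large $i$ it lies in one of the sets $W^j$. That $j$ is then the reporter's only best reply. His limit strategy is a best reply to every term of the sequence. Hence it is a pure strategy $j$, and $\s^i\in W^j$ for all large $i$.

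By Axiom P, every point of $\S^1$ has a supporting sequence in $G^2$. So the reporter's strategy is pure throughout $\S^1$. As $\S^1$ is connected, it is the same strategy $j$ at all points. Every point of $\S^*$ is thus supported by a sequence in $W^j$. The sequence of Step 5 is one such sequence, and it lies eventually outside $F$.
\end{proof}

\section{Proof of Theorem \ref{thm ess}}

Suppose that $\S^*\in\varphi(G)$ is not an essential component. Being connected, it then contains no essential component. There are finitely many components, so $\S^*$ has a closed semialgebraic neighborhood $U$ that contains no essential component either. We construct a test that has no outcomes near $\S^*$.

\step{Step 1---Fixed-Point Preliminaries.} For $g\in\Re^K$, let $G\oplus g$ be the game in which each strategy $k$ earns its owner a bonus $g_k$. For $x>0$ let
\[
Z[x]=\{(t,\s)\in T\times U\mid \s\text{ is an equilibrium of }G\oplus(-xt)\}.
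\]
We claim that $Z[x]$ is removable. Let $\nabla G(\s)\in\Re^K$ list the payoffs of the pure strategies against $\s$. For $z\in\Re^K$, let $\s(z)$ be the nearest point of $\S$ and put $g(z)=z-\s(z)-\nabla G(\s(z))$. As in \cite{KM1986}, the map $z\mapsto(g(z),\s(z))$ is a homeomorphism of $\Re^K$ onto the graph of equilibria of the games $G\oplus g$, and $g$ is proper. The local degree of $g$ at a component of $g^{-1}(0)$ is the index of the corresponding component of equilibria of $G$; this is the commutativity property of the index, applied to the map $\s\mapsto\s(\s+\nabla G(\s))$ of \cite{GPS1993}.

Choose $c\in\intr T$ with all coordinates equal. The games $G\oplus(-xt)$ and $G\oplus x(c-t)$ have the same equilibria. So $Z[x]\setminus\partial Z[x]$ is identified with a closed subset of the open set $g^{-1}(x(c-\intr T))\subseteq\Re^K$. Consider a component of this open set that is contained in $Z[x]$. The degree of $g$ on it is a sum of indices of components of equilibria that lie in $U$, and so is zero. By (T2) and (T1), $Z[x]$ is removable. Let $v$ be the map given by Lemma \ref{lem steering}.

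\step{Step 2---Turning Trembles into Payoff Perturbations.} Obtain $\bar G$ from $G$ by adding a copy $s^-$ of every pure strategy $s$. The copy has the same consequences as $s$, except that it costs its user $1$. Let $\pi:\bar\S\to\S$ replace each $s^-$ with $s$. The copies are strictly dominated, and the map $\pi$ shows that they are strongly irrelevant. By Axiom D$^*$, $\S^*\in\varphi(\bar G)$.

Define a test of $\bar G$ with $A_n=S_n\cup\{*\}$ and with the vector $v(x,t,\pi(\rho))$. Let $\kappa_n(s,s)=s^-$ for $s\in S_n$, and let $\kappa_n$ leave the player's choice unchanged in all other cases. Then $\pi(f(x,t,\rho))=\pi(\rho)$; call this profile $\s$. Under the test, choosing $s$ yields $G_n(s,\s_{-n})-xt_s$, while choosing $s^-$ yields $G_n(s,\s_{-n})-1$. So if $0<x<1$ and $R(x,t,\rho)=0$, then $\s$ is an equilibrium of $G\oplus(-xt)$, and $t$ maximizes $\langle\,\cdot\,,v(x,t,\s)\rangle$. For small $x$, the choice of $v$ then implies that $\s\notin U$.

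Thus $F=\pi^{-1}(U)$ contains no $x$-outcome for small $x$. But $F$ is a neighborhood of $\S^*$ in $\bar\S$, which contradicts part (1) of Proposition \ref{prop test}. Hence $\S^*$ is an essential component. It contains a stable set by \cite{DR2003}; see also Lemma \ref{lem index}. $\Box$

\section{Proof of Theorems \ref{thm stable} and \ref{thm generic}}

Stable sets contain proper equilibria, which induce quasi-perfect equilibria \cite{vD1984}. So stability satisfies Axiom B. Axioms P and C are among the results quoted in Section 2. Axiom H holds because an essential component contains a stable set. Axioms D$^*$ and I$^\circ$ are verified in the appendix. It remains to derive the consequences of the axioms.

For a branch $X$ and small $x>0$, let $X[x]$ be the closure in $T\times\S$ of the set $\{(t,\s)\mid t\in\intr T,\ (xt,\s)\in X\}$. Then $X[x]\setminus\partial X[x]$ is a copy of $X_x$. Call the branch \emph{removable} if $X[x]$ is removable for all small $x>0$.

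\begin{proposition}\label{prop branch}
Let $\varphi$ satisfy Axioms B, D$^*$, and I$^\circ$. Let $\S^*$ be a solution of any finite game, and let $U$ be a closed semialgebraic neighborhood of $\S^*$. Then some branch $X$ over $U$ is not removable. If $\varphi$ also satisfies Axiom P, then $X$ can be chosen so that $\S^*\subseteq\L(X)$.
\end{proposition}

\begin{proof}
Let $X^1,\ldots,X^r\subseteq E_{\e_0}$ be the branches over $U$.

\step{Step 1---Separating the Branches.} For a fixed $\s$, the set of $\eta$ with $(\eta,\s)\in E_{\e_0}$ is convex. Hence distinct branches have disjoint projections on $\S$. Let $C^j$ be the projection of $X^j_{\e_0/2}$ on $\S$.

We claim that every completely mixed $\s$ in the closure of $C^j$ lies in the projection of $X^j$. Take $(\eta^i,\s^i)\in X^j_{\e_0/2}$ with $\s^i\to\s$. Choose $\g>0$ smaller than $\e_0/(4d)$ and than every coordinate of $\s$. For large $i$, we can raise to $\g$ all the coordinates of $\eta^i$ that are below $\g$ and still have a point of $E_{\e_0}$, because those coordinates belong to best replies. By convexity the new point is in $X^j$. A subsequence of the new points converges in $E_{\e_0}$, where $X^j$ is closed. This proves the claim.

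It follows that the disjoint open semialgebraic sets
\[
W^j=\{\s\in\S\mid \dist(\s,C^j)<\dist(\s,C^l)\text{ for all }l\ne j\}
\]
satisfy $C^j\subseteq W^j$. Now let $\s^i$ support a point $\s\in\S^*$. Put $\eta^i_k=\s^i_k$ if $\s_k=0$, and $\eta^i_k=\s^i_k/i$ otherwise. Then $\eta^i\to0$, and for large $i$ the pair $(\eta^i,\s^i)$ lies in some $X^j_{\e_0/2}$. So the sequence lies eventually in $\bigcup_jW^j$. Moreover, if it lies in a single $W^j$, then $\s\in\L(X^j)$.

\step{Step 2---The Test.} Let $Z[x]$ be the union of the sets $X^j[x]$ for the removable branches, together with all $(t,\s)\in\partial T\times U$ such that $\s$ is an equilibrium of $G(xt)$. These compact sets overlap only over $\partial T$, where all the extensions agree with the projection. So $Z[x]$ is removable for small $x$. Take $v$ from Lemma \ref{lem steering}, and use the overriding test with the vector $v(x,t,f(x,t,\rho))$.

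Let $x>0$ be small, and let $\s=f(x,t,\rho)\in U$ have zero regret. Then $\s$ is an equilibrium of $G(xt)$, and $(t,\s)\notin Z[x]$. Hence $t$ is interior, and $(xt,\s)$ lies in a branch that is not removable. Let $W$ be the union of the sets $W^j$ for those branches. We have shown that $F=U\setminus W$ contains no $x$-outcome.

Since $U$ is a neighborhood of $\S^*$, part (1) of Proposition \ref{prop test} shows that $W$ is nonempty. Under Axiom P, take $j$ from part (2). Then $\S^*\subseteq\L(X^j)$ by Step 1. Some sequence in $W^j\setminus F$ converges to a point of $\S^*$, so $W^j$ meets $W$. Thus $X^j$ is not removable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm stable}]
Let $\varphi$ satisfy Axioms B, D$^*$, I$^\circ$, C, and H. Let $\S^*\in\varphi(G)$, and let $U$ be a closed semialgebraic neighborhood of $\S^*$. As $X$ ranges over the branches over $U$ and $x$ over the small positive numbers, the pairs $(X[x],\partial X[x])$ have finitely many homeomorphism types. Choose an integer $m\ge2$ that annihilates the torsion in all of their $d$-th stable cohomotopy groups.

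\step{Step 1---A Game with an Equilibrium of Index $\pm m$.} Let $G_m$ be the game of Example \ref{ex equations} for the real and imaginary parts of the following equations in complex variables $z_1,\ldots,z_m$:
\[
z_2=z_1,\qquad z_{j+1}=z_1z_j\quad(2\le j<m),\qquad z_1z_m=w.
\]
They express all the variables in terms of $z_1$ and reduce to $z_1^m=w$. Let $U_m$ be the set of profiles in which all the means lie in $[-3/4,3/4]$. It contains exactly one equilibrium $o_m$ of $G_m$, at which $w=0$ and all the means are zero. After player $0$'s strictly dominated strategies are deleted, $o_m$ is completely mixed. Its index is thus, up to sign, the local degree of the system of indifference equations, which is $\pm m$. By Axiom H, $\{o_m\}\in\varphi(G_m)$.

Let $T'$ be the polytope of perturbations of $G_m$, of dimension $d'=8m+5$. There is just one branch $Y$ over $U_m$. It has $\L(Y)=\{o_m\}$ and
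\[
Y[x]\cong\{(t,z)\in T'\times\mathbb{C}\mid z^m=x\,w(t_0)\}.
\]
Take a radial homeomorphism, centered at an interior point of $T'$ where $w=0$, from $T'$ to a product $D^2\times D^{d'-2}$ of unit disks, using $w$ as the first coordinate. It identifies the projection $Y[x]\to T'$ with the map $(z,y)\mapsto(z^m,y)$. So $Y[x]$ is a $d'$-ball, and its projection has degree $m$.

\step{Step 2---Composition.} By Axiom C, $\S^*\times\{o_m\}$ is a solution of $G\times G_m$. The branches over $U\times U_m$ are the germs $X\times Y$, where $X$ is a branch over $U$. Moreover, $(X\times Y)[x]=X[x]\times Y[x]$.

Suppose $X$ is not essential. By (T3), the stable cohomotopy class of its projection has finite order for all small $x$, and so is annihilated by $m$. The class of the projection of $X[x]\times Y[x]$ is, up to sign, $m$ times the $d'$-fold suspension of that class. Hence it is zero. Also,
\[
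\dim(X[x]\times Y[x])\le 2d+d'\le 2(d+d')-4 .
\]
By (T3), $X\times Y$ is removable.

Proposition \ref{prop branch}, applied to $G\times G_m$, now shows that some branch $X$ over $U$ is essential. Under Axiom P, it shows that $X$ can be chosen with $\S^*\times\{o_m\}\subseteq\L(X)\times\{o_m\}$. Since $U$ was arbitrary, Lemma \ref{lem criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm generic}]
We assume, as usual, that every move of Nature has positive probability. We use enabling strategies \cite{GW2002}. Let $\mathcal A$ be the set of actions that are their owner's last action on the path to some terminal node. For $a\in\mathcal A$, let $q_a(\s)$ be the probability that the owner chooses $a$ and all his actions leading to it. The map $q$ is linear, and its fibers are the classes of equivalent profiles. Payoffs are multilinear in $q$. Let $E'(u)$ be the image of $E$ under $(\eta,\s)\mapsto(\eta,q(\s))$. It is the graph, over $\intr T$, of the equilibria of the games whose strategy polytopes are $\Pi(\eta)=\{q(\s)\mid \s\in\S,\ \s\ge\eta\}$. The map $E\to E'(u)$ is proper, with convex fibers $\{\s\ge\eta\mid q(\s)=q\}$.

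\step{Step 1---Genericity.} Let $D$ be the dimension of the space of payoffs. Let $\mathcal E$ be the set of $(u,\eta,q)$ with $(\eta,q)\in E'(u)$. For $a\in\mathcal A$, let $y_a(u,q)$ be the coefficient of $q_a$ in its owner's payoff. Choose a terminal node at which $a$ is his last action, and let $u_a$ be his payoff there. Let $u^0$ collect the remaining payoffs. For fixed $u^0$ and $q\gg0$, the map $(u_a)\mapsto(y_a)$ is an affine bijection. Moreover, $q$ is an equilibrium iff it is the point of $\Pi(\eta)$ nearest to $q+y$. Hence $(u,\eta,q)\mapsto(u^0,\eta,q+y)$ is a homeomorphism from $\mathcal E$ onto an open convex subset of $\Re^{D+d}$. Apply generic local triviality to the projection of $\mathcal E$ on the payoffs. It shows that for generic $u$, the space $\Re^D\times E'(u)$ is homeomorphic to an open subset of $\Re^{D+d}$. Fix such a $u$.

\step{Step 2---Inessential Branches Are Removable.} Let $\S^*$ be a solution. Let $U$ be the inverse image under $q$ of a closed semialgebraic neighborhood of $q(\S^*)$. A branch $X$ over $U$ is a union of fibers of $E\to E'(u)$. By the Vietoris--Begle theorem, $X_x$ has the same cohomology as its image, which is closed in the part of $E'(u)$ where $\|\eta\|<x$. Apply (T2) to the product of this image with $\Re^D$. It shows that $H^k_c(X_x;\Z)$ is zero for $k>d$ and free for $k=d$. So if $X$ is not essential, its projection is zero in integral cohomology too, and $X$ is removable by (T1).

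By Proposition \ref{prop branch}, some branch $X$ over $U$ is essential, and under Axiom P we may assume that $\S^*\subseteq\L(X)$. Let the neighborhood shrink to $q(\S^*)$ and take a Hausdorff limit of the sets $\L(X)$. We obtain a stable set $\S'$ with $q(\S')\subseteq q(\S^*)$. Under Axiom P we also have $\S^*\subseteq\S'$, so that $q(\S')=q(\S^*)$.
\end{proof}

\section{Some Remarks on the Axioms}

The proof of Theorem \ref{thm stable} invokes Axiom H only for the games $G_m$, and Axiom C only for compositions with those games. Like the theorems of \cite{GW2012} and GW, it identifies the largest solution concept allowed by the axioms. It does not say that every stable set must be selected.

We have not settled two questions. The first is whether Axiom P can be weakened to admissibility when there are more than two players. Step 6 in the proof of Proposition \ref{prop test} needs all the calculators to respond to the same sequence, and admissibility does not provide that. The second is whether sequential equilibrium can replace quasi-perfection in Axiom B. Our construction relies on optimality along the sequence, which sequential rationality does not require.

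\appendix

\section{Verifying the Axioms for Stability}

\begin{proposition}\label{prop verify}
Stability and $2$-stability satisfy Axioms D$^*$ and I$^\circ$.
\end{proposition}

We deduce this from one lemma, in the spirit of Mertens's small-worlds theorem \cite{M1992}. Coefficients are in $\Q$ or in $\Z/2$, and degrees are read in that field.

Let $W$ be locally compact and let $g:W\to\Re^a$ be continuous. Let $Z$ be a compact, relatively open subset of $g^{-1}(0)$. Pulling back the generator of $H^a(\Re^a,\Re^a\setminus\{0\})$ near $Z$ gives a class $e(g;Z)\in H_c^a(W)$. We write $e(g)$ when $Z=g^{-1}(0)$. A germ is essential over an open convex set $V$ iff $e(\proj-\eta^0)\ne0$ on its part over $V$, where $\eta^0$ is any point of $V$. These classes have the following standard properties.
\begin{enumerate}
\item[(E1)] They commute with extension by zero from open subsets and with pullback by proper maps. They are unchanged by a homotopy along which the sets $Z$ form a compact, relatively open set of zeros.
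\item[(E2)] If $e(g,h)\ne0$, then $e(g|_{h^{-1}(0)})\ne0$. Indeed, the first class is the product of the second with the pullback under $h$ of the generator.
\item[(E3)] Let $B$ be connected, let $h:B\times\Re^c\to\Re^c$ be continuous, and let $Z$ be open and closed in $h^{-1}(0)$ and bounded in $\Re^c$. Then the local degree $m$ of $h(b,\cdot)$ on $Z$ does not depend on $b$. If $g$ is defined on $B$ and has a compact set of zeros, then $e(g,h;Z\cap g^{-1}(0))=\pm m\,e(g)\times e(\mathrm{id})$.
\end{enumerate}

\begin{lemma}[Demichelis and Ritzberger \cite{DR2003}]\label{lem index}
Every essential component contains a stable set.
\end{lemma}

\begin{proof}
Let $U$ be a closed semialgebraic neighborhood of the component that contains no other equilibria. Write the equilibria of $G(\eta)$ as the zeros of the displacement $h(\eta,\cdot)$ of a Nash map. Over $B=\intr T_\e$ with $\e$ small, the branches over $U$ are open and closed in $h^{-1}(0)$, and their local degrees sum to the index. One of these degrees is nonzero. By (E3) and (E2), with $g=\eta-\eta^0$, that branch is essential. Now apply Lemma \ref{lem criterion}.
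\end{proof}

\begin{lemma}\label{lem transfer}
Let $\tilde G$ be a game whose perturbations are written $(\eta,\mu)\in\Re^K\times\Re^{K'}$. Let $\Omega$ be a polytope. Suppose given continuous semialgebraic maps
\[
f:\tilde\S\to\S,\qquad \chi:\tilde\S\to\Omega,\qquad a:\Omega\to(0,1]^\N,\qquad \xi:\Omega\to\Re^K_+,
\]
and a continuous map $\Psi:[0,\d]^{K'}\times\S\times\Omega\to\Omega$. Put $\theta(\eta,\w)=(a_n(\w)\eta_n+\xi_n(\w))_n$. Assume that:
\begin{enumerate}
\item $a=1$ and $\xi=0$ at every fixed point of $\Psi(0,\s,\cdot)$, for every $\s$;
\item for all small $(\eta,\mu)\gg0$, the map $(f,\chi)$ is a bijection from the equilibria of $\tilde G(\eta,\mu)$ onto the pairs $(\s,\w)$ such that $\w=\Psi(\mu,\s,\w)$ and $\s$ is an equilibrium of $G(\theta(\eta,\w))$.
\end{enumerate}
Then the stable sets of $G$ are the $f$-images of the stable sets of $\tilde G$.
\end{lemma}

\begin{proof}
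Use (2) to regard the graph $\tilde E$ of $\tilde G$, over small perturbations, as a set of points $(\eta,\mu,\s,\w)$. Define $\Phi:\tilde E\to E$ by $\Phi(\eta,\mu,\s,\w)=(\theta(\eta,\w),\s)$.

By (1) and compactness, $a\to1$ and $\xi\to0$ as $\mu\to0$, uniformly over the fixed points of all the maps $\Psi(\mu,\s,\cdot)$. In particular, $\theta\to0$ as $(\eta,\mu)\to0$. We can also choose a continuous function $\nu(\eta)>0$ such that, when $\max\mu\le\nu(\eta)$, all the numbers $1-a_n$ and $\xi_k$ at these fixed points are at most $\frac12\min_k\eta_k$. Let $\theta_s(\eta,\w)=(1-s)\eta+s\theta(\eta,\w)$ for $s\in[0,1]$, and let $\theta_s^{-1}(\cdot,\w)$ be the inverse of $\theta_s(\cdot,\w)$. At these fixed points we then have
\begin{equation}\label{eq comparable}
\max\mu\le\nu(\eta)\quad\Longrightarrow\quad \theta_s(\eta,\w),\ \theta_s^{-1}(\eta,\w)\in[\eta/2,\,2\eta].
\end{equation}
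Below, $Q=(0,\e)^K$ and $Q'=(0,\e)^{K'}$ are small cubes, and we may assume that $\nu<\e$.

\step{Step 1---Images Are Stable.} Let $\tilde\S^*$ be stable in $\tilde G$, and let $U$ be a closed semialgebraic neighborhood of $f(\tilde\S^*)$. By Lemma \ref{lem criterion}, there is an essential branch $Y$ over $f^{-1}(U)$ with $\tilde\S^*\subseteq\L(Y)$. By connectedness, $\Phi$ maps the part of $Y$ over small perturbations into a single branch $X$ over $U$. Then $f(\tilde\S^*)\subseteq\L(X)$, and it suffices to show that $X$ is essential.

Restrict $Y$ to $Q\times Q'$. Let $Y'$ be the subset on which every coordinate of $\mu$ equals $\nu(\eta)$, and take $\eta^0\in(0,\e/4)^K$. By (E1), the class $e(\eta-\eta^0,\mu-\nu(\eta)\mathbf 1)$ equals $e(\eta-\eta^0,\mu-\nu(\eta^0)\mathbf 1)$, which is nonzero. By (E2), $e(\eta-\eta^0)\ne0$ on $Y'$. By \eqref{eq comparable}, the homotopy $\theta_s-\eta^0$ on $Y'$ has a compact set of zeros. Hence $e(\theta-\eta^0)\ne0$ on $Y'$. Again by \eqref{eq comparable}, $\Phi$ maps the open subset of $Y'$ where $\theta\in(0,\e/4)^K$ properly into the part of $X$ over $(0,\e/4)^K$. So $X$ is essential, by (E1).

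\step{Step 2---Stable Sets Lift.} Let $X\subseteq E_{\e_0}$ be a germ that is essential over $\intr T_{\e_0}$. We find an essential germ of $\tilde G$ whose limit set has image $\L(X)$. Taking Hausdorff limits then shows that every stable set of $G$ is the image of a stable set of $\tilde G$.

Over small perturbations, $\Phi^{-1}(X)$ is a disjoint union of finitely many germs $Y^j$. Take $Q\times Q'$ within that range, with $\e\le\e_0$. Let $A$ be the affine hull of $\Omega$, and extend $a$, $\xi$, and $\Psi$ to $A$ through a retraction onto $\Omega$. Let $W=X\times Q'\times A$, with points $(\eta',\s,\mu,\w)$. On $W$ define
\[
h=\w-\Psi(\mu,\s,\w),\qquad \eta=\theta_1^{-1}(\eta',\w).
\]
The part of $\bigcup_jY^j$ over $Q\times Q'$ is then the set $\{h=0,\ \eta\in Q\}\subseteq W$.

Let $B$ be the set of $(\eta',\s,\mu)\in X_{\e/2}\times Q'$ with $\max\mu<\nu(\eta')$. It is connected and open in $X\times Q'$. By \eqref{eq comparable}, every zero of $h$ over $B$ has $\eta\in Q$. So the germs $Y^j$ partition these zeros into open and closed sets. Their local degrees $m_j$ are constant on $B$ and sum to $1$. Fix $j$ with $m_j\ne0$. Then $Y^j$ has a point over every point of $B$, and at that point $\eta\le2\eta'$. It follows that $f(\L(Y^j))=\L(X)$.

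Choose $\eta^0\gg0$ with $\|\eta^0\|<\e/4$. Choose $\mu^0\in Q'$ with $\max\mu^0<\nu(\eta')$ for all $\eta'\in[\eta^0/2,2\eta^0]$. At a zero of the homotopy $(\theta_s^{-1}(\eta',\w)-\eta^0,\ \mu-\mu^0,\ h)$ we have $\eta'=\theta_s(\eta^0,\w)\in[\eta^0/2,2\eta^0]$. Hence these zeros form a compact subset of $B\times A$. Localize at those that lie in $Y^j$. By (E1) and (E3), we have in $H^*_c(W)$
\[
e(\eta-\eta^0,\mu-\mu^0,h;\,Y^j)=\pm m_j\,e(\eta'-\eta^0)\times e(\mu-\mu^0)\times e(\mathrm{id}_A)\ne0 .
\]
Apply (E2) on the open subset of $W$ obtained from $\{\eta\in Q\}$ by deleting the other germs $Y^l$. It shows that $Y^j$ is essential.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop verify}]
\emph{Axiom D$^*$.} Let $\tilde G=\bar G$, and let $\mu$ be the perturbation of the added strategies. These strategies are strictly inferior against completely mixed profiles. So an equilibrium of $\bar G(\eta,\mu)$ has the form $(\rho,\mu)$, where $\rho$ gives the probabilities of the original strategies. By multilinearity, $f_n(\rho,\mu)=a_n\rho_n+\xi_n$, where
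\[
a_n=\prod_{m\ne n}(1-|\mu_m|),\qquad \xi_n=\sum_{\bar s\notin S}(\rho,\mu)(\bar s)\,f_n(\bar s).
\]
Let $\Omega=[1/2,1]^\N\times T$, with coordinates $(a,\xi)$. Let $\chi$ be given by these formulas, with $a_n$ truncated below at $1/2$. Let $\Psi(\mu,\s,a,\xi)=\chi(\rho,\mu)$, where $\rho$ is the point nearest to $((\s_n-\xi_n)/a_n)_n$ for which $(\rho,\mu)\in\bar\S$. Condition (1) of Lemma \ref{lem transfer} is immediate.

For condition (2), note that at a fixed point $|\xi_n|=1-a_n(1-|\mu_n|)$. If also $\s\ge\theta$, then $(\s_n-\xi_n)/a_n$ is nonnegative with sum $1-|\mu_n|$. So it equals $\rho_n$, and $\s=f(\rho,\mu)$. Moreover, $\s_n-\theta_n=a_n(\rho_n-\eta_n)$. For small $\mu$, the best replies to $(\rho,\mu)$ in $\bar G$ are the best replies to $\s$ in $G$. Hence $(\rho,\mu)$ is an equilibrium of $\bar G(\eta,\mu)$ iff $\s$ is an equilibrium of $G(\theta)$, which gives (2). Stable sets of $\bar G$ lie in $\S$, where $f$ is the identity. So the two games have the same stable sets.

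\emph{Axiom I$^\circ$.} An overriding embedding factors into a duplication of pure strategies and an overriding embedding in which each $\pi_n$ is the identity; to see this, lift $\xi_n$ through a right inverse of $\pi_n$. Duplication is covered by the results quoted in Section 2. So assume that each $\pi_n$ is the identity and that $O$ is nonempty.

Let $\mu$ be the outsiders' perturbation, let $\Omega=\tilde\S_O$, and let $\chi$ be the projection on $\Omega$. Take $\xi$ from the embedding and put $a_n=\max\{1/2,\,1-|\xi_n|\}$. Given $(\mu,\s,\w)$, let $\rho$ be the point of $\S$ nearest to $((\s_n-\xi_n(\w))/a_n(\w))_n$. Let $\Psi(\mu,\s,\w)$ be the point of $\{\w'\in\Omega\mid\w'\ge\mu\}$ nearest to $\w+\nabla_O\tilde G(\rho,\w)$, where $\nabla_O\tilde G$ lists the payoffs of the outsiders' pure strategies. The fixed points of $\Psi$ are the profiles $\w$ that are perturbed equilibria of the outsiders against the corresponding $\rho$. So condition (1) of Lemma \ref{lem transfer} follows from condition (1) of Definition \ref{def embedding}.

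For small $\mu$, the outsiders' perturbed equilibria against any $\rho$ are close to $\bar\S_O$. There $a_n=1-|\xi_n|$, and an insider's best replies in $\tilde G$ are his best replies to $\s=f(\rho,\w)$ in $G$. As before, $\s\ge\theta$ implies $\rho_n=(\s_n-\xi_n)/a_n$ and $\s_n-\theta_n=a_n(\rho_n-\eta_n)$. This gives condition (2), and Lemma \ref{lem transfer} completes the proof.
\end{proof}

\end{document}
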